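\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{conj}{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\na}{\nabla}
\newcommand{\e}{\varepsilon}

\begin{document}

\title[K\"ahler surfaces with $\Ric>0$]{A complete K\"ahler surface with positive Ricci curvature and infinite topological type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a complete simply connected K\"ahler surface $M$ with $\Ric>0$, $b_2(M)=\infty$ and $\int_M\Ric^2=\infty$. Hence Yau's compactification conjecture for positive Ricci curvature is false in complex dimension two, the dimension left open by the threefolds of Liu and Zhu. As an application, the Cohn-Vossen type inequality conjectured by Yang and Yau fails in every degree $k\geq2$ and every dimension $n\geq k$.
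\end{abstract}

\maketitle

\section{Introduction}

Let $(M,\omega)$ be a complete K\"ahler manifold of complex dimension $n$. We write $\Ric$ for both the Ricci tensor and the Ricci form, and $S$ for the scalar curvature. $M$ is called compactifiable if it is biholomorphic to the complement of an analytic subset in a compact K\"ahler manifold. A compactifiable manifold has finite Betti numbers. The following conjecture goes back to Yau (see \cite{Yau-1987} and \cite[Conjecture 1.1]{LiuZhu}).

\begin{conj}\label{conj1}
A complete K\"ahler manifold with $\Ric>0$ is compactifiable.
\end{conj}

It is tied to the Yang--Yau conjecture, a K\"ahler version of the Cohn-Vossen inequality (see \cite{Yang} and \cite[Conjecture 1.3]{LiuZhu}).

\begin{conj}\label{conj2}
If $M$ is complete and noncompact with $\Ric\geq0$, then for $1\leq k\leq n$
$$\limsup_{r\to\infty}\ r^{2k-2n}\int_{B_r}\Ric^k\wedge\,\omega^{n-k}<\infty.$$
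\end{conj}

Both statements are classical for $n=1$. Mok \cite{Mok} and Liu \cite{Liu} obtained compactifications under further hypotheses, which include Euclidean volume growth and quadratic curvature decay. The Ricci flat surfaces of Anderson, Kronheimer and LeBrun \cite{AKL} have $b_2=\infty$, so $\Ric\geq0$ is not enough in Conjecture \ref{conj1}. Very recently, Liu and Zhu proved the following.

\begin{thm}\cite{LiuZhu}
In complex dimension three, Conjecture \ref{conj1} and the case $k=3$ of Conjecture \ref{conj2} are false.
\end{thm}

\begin{remark}
Products with projective spaces then give counterexamples for all $n\geq3$. To our knowledge, both conjectures have remained open for surfaces.
\end{remark}

Our main result settles this remaining dimension.

\begin{thm}\label{main}
There is a complete simply connected K\"ahler manifold $M$ of complex dimension two such that $\Ric>0$ everywhere,
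$$b_2(M)=\infty\qquad\text{and}\qquad\int_M\Ric^2=\infty.$$
In particular, $M$ is not homotopy equivalent to any compactifiable manifold.
\end{thm}

\begin{cor}\label{cor}
Conjecture \ref{conj1} holds in dimension $n$ if and only if $n=1$. Conjecture \ref{conj2} is false for every pair $(k,n)$ with $2\leq k\leq n$.
\end{cor}

One obstacle is special to surfaces. On a smooth K\"ahler surface with $\Ric>0$, an irreducible compact curve of negative self-intersection is a $(-1)$-curve, so the infinite chains of $(-2)$-curves in \cite{AKL} are not available. We pass instead through a toric orbifold $X$ containing an infinite chain of curves, on each of which $-K_X$ is positive. Consecutive curves meet at singular points of the kind smoothed by Wahl \cite{Wahl}. Related chains occur in \cite{HP} and \cite{HTU}. We construct a complete metric with $\Ric>0$ on $X$, and then remove the singular points one at a time by compactly supported deformations. The deformations are the mutations of toric geometry (see \cite{Ilten}), and the metrics are glued along the lines of \cite{BR}.

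The metric on $X$ comes from a real Monge--Amp\`ere equation between two infinite measures, and the main difficulty is to keep approximate solutions from escaping to infinity. Our estimate resembles an argument of Chan \cite{Chan}, which builds on \cite{CMM}, \cite{Deruelle} and \cite{MSW}. On a steady K\"ahler Ricci soliton with $\Ric\geq0$, the function $S^2-2|\Ric|^2$, which is a multiple of the density of $\Ric^2\wedge\omega^{n-2}$, is both nonnegative and a divergence. Chan integrates such expressions against cut off functions and weights, and a sublinear growth condition removes the boundary term. With torus symmetry, the divergence structure of a Monge--Amp\`ere density is available without any soliton equation. In Lemma \ref{key} we use it to form a nonnegative divergence from a solution and a barrier. The K\"ahler class is chosen to make the boundary term sublinear, and a similar integration by parts gives an a priori bound instead of a splitting. We also use a Killing potential $f$, whose gradient bound gives completeness.

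Section 2 describes $X$ and lists the results that we quote. In Section 3, we prove Theorem \ref{main} and Corollary \ref{cor}, granting the existence of the metric on $X$ (Proposition \ref{toric}). Section 4 constructs the potential of this metric, and Section 5 shows that the metric is smooth and complete.

\section{Preliminaries and notations}

We put $dd^c=\sqrt{-1}\partial\bar\partial$ and $v_\pm=\max(\pm v,0)$. The letters $c$ and $C$ denote positive constants which may change from line to line.

Starting from $\nu_0=(0,1)$ and $k_0=1$, define $\nu_j=(a_j,-b_j)\in\Z^2$ by
\begin{gather*}
m_j=(k_j,1),\qquad h_j=\la m_j,\nu_j\ra,\\
\nu_{j+1}=\nu_j+h_j(1,-k_j),\qquad k_{j+1}=6a_{j+1}.
\end{gather*}
Thus $\nu_1=(1,0)$, $\nu_2=(7,-36)$, $h_0=1$ and $h_1=6$. Let $q_j=-m_j/h_j$, and let $\sigma_j=b_j/a_j$ for $j\geq1$.

\begin{lma}\label{fan}
\begin{enumerate}
\item $\nu_j$ is primitive, $a_j$ is prime to $h_j$, and $h_j$ and $k_j$ are strictly increasing.
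\item $\la q_j,\nu_i\ra\geq-1$, with equality exactly for $i=j,j+1$. Moreover $\la m_j,\nu_i\ra<0$ for $i\geq j+2$.
\item $\sigma_j$ increases strictly to $\infty$, and $\sigma_j^2\geq2a_j$ for $j\geq2$.
\end{enumerate}
\end{lma}

\begin{proof}
If $h_j>0$, then $k_{j+1}>k_j$ and $h_{j+1}=h_j+(k_{j+1}-k_j)a_{j+1}>h_j$. The map $\nu\mapsto\nu+\la m_j,\nu\ra(1,-k_j)$ is unimodular, and $(1,0),m_j$ is a basis of $\Z^2$. This gives (1). Part (2) follows from $\la m_j,\nu_{i+1}-\nu_i\ra=h_i(k_j-k_i)$ and $h_{j+1}>h_j$. Finally $\sigma_{j+1}=k_j-h_j/a_{j+1}\in[k_j-1,k_j)$, and for $j\geq1$ we have $2a_{j+1}\leq2a_j+12a_j^2\leq(6a_j-1)^2$.
\end{proof}

Let $X$ be the toric surface of the infinite fan whose maximal cones are spanned by $\nu_j,\nu_{j+1}$, $j\geq0$. Let $(w_1,w_2)$ be the coordinates on its torus and put
$$x=(s,t)=(\log|w_1|^2,\log|w_2|^2).$$
Functions of $x$ are regarded as functions on the torus, and ``invariant'' refers to the compact torus. $X$ is covered by the orbifold charts $U_j=\C^2/\Gamma_j$, in which
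\begin{equation}\label{chart}
x=\nu_j\log|z_1|^2+\nu_{j+1}\log|z_2|^2,\qquad \la q_j,x\ra=-\log|z_1z_2|^2.
\end{equation}
Here $\Gamma_j$ is the diagonal group whose invariant Laurent monomials are generated by
\begin{equation}\label{monomials}
w_1=(z_1z_2)^{a_j}z_2^{h_j}\qquad\text{and}\qquad w_1^{k_j}w_2=(z_1z_2)^{h_j}.
\end{equation}
In particular $U_0=\C^2$. Let $P_j$ be the origin of $U_j$ and $D_j$ the divisor of $\nu_j$. In $U_j$ we have $D_j=\{z_1=0\}$ and $D_{j+1}=\{z_2=0\}$. For $j\geq1$, $P_j$ is singular and $D_j$ is a compact curve joining $P_{j-1}$ to $P_j$. Smoothness on $X$ is always meant in the orbifold sense.

By a \emph{toric metric} on $X$ we mean a K\"ahler form $dd^c\phi(x)$ such that, for some $v_j\in\R^2$, each function $\varphi_j=\phi-\la v_j,x\ra$ is smooth on $U_j$. Its Ricci form is $dd^cu$, where
\begin{equation}\label{MA}
\det D^2\phi=e^{-u}.
\end{equation}

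We shall use the following known results.

\smallskip
\noindent(A) Let $\Delta'\subset\R^2$ be a compact convex polygon and $\rho\geq0$ a function on $\R^2$ whose integral is the area of $\Delta'$. Up to a constant, there is a unique convex function $\psi$ on the interior of $\Delta'$ whose gradient pushes Lebesgue measure to $\rho\,dx$ \cite{McCann}. If $\rho$ is smooth and positive, the Legendre transform $\phi$ of $\psi$ is an Alexandrov solution of $\det D^2\phi=\rho$ on $\R^2$ \cite{Caffarelli}. In the plane, Alexandrov solutions with smooth positive right side are smooth and strictly convex (see \cite{Figalli}). So $\na\phi$ is a diffeomorphism onto the interior of $\Delta'$.

\smallskip
\noindent(B) On a compact K\"ahler orbifold, each K\"ahler class contains a unique metric with a given smooth positive volume form of the right total mass (\cite{Yau-1978}, \cite[Section 6.5]{Joyce}).

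\smallskip
\noindent(C) Let $(Y,\omega)$ be an ALE K\"ahler surface with radius function $r$. Write $\cO(r^\mu)$ for a tensor whose $l$-th derivative is $O(r^{\mu-l})$ at infinity for all $l$. If $F=\cO(r^{-3})$, there is $v=\cO(r^{-1})$ with $\omega+dd^cv>0$ and $(\omega+dd^cv)^2=e^F\omega^2$. If $F=\cO(r^{-1/2})$, there is $v=\cO(r^{3/2})$ with $\tr_\omega dd^cv=F$. See \cite[Section 2]{CH}.

\section{Proof of Theorem \ref{main}}

By Proposition \ref{toric} below, $X$ has a complete toric metric $\omega_X$ with $\Ric>0$ and $\int_X\Ric^2=\infty$. In this section we remove its singular points.

We begin with the local model. Fix $j\geq1$ and write $h=h_j\geq6$, $a=a_j$ and $\varpi=w_1^{k_j}w_2$. On $U_j$ let $r=|z|$, $\alpha=z_1^h$, $\beta=z_2^h$ and $\gamma=z_1z_2$. By (\ref{monomials}), $\varpi=\alpha\beta$ and $U_j=Y_0$, where
$$Y_\e=\{\alpha\beta=\gamma^h-\e\}/\Z_h$$
and $\Z_h$ acts with weights $(a,-a,1)$. For $\e>0$ the action is free, and $Y_\e$ is a smooth Stein surface. Let $\C^*$ act on $X$ by $\lambda\cdot(w_1,w_2)=(\lambda w_1,\lambda^{-k_j}w_2)$. This action preserves $\varpi$, and it sends $(\alpha,\beta,\gamma)$ to $(\lambda^{-1}\alpha,\lambda\beta,\gamma)$.

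Let $0\leq\theta\leq1$ be a smooth function of $|z_2|/|z_1|$, equal to $1$ for $|z_2|\leq|z_1|/2$ and to $0$ for $|z_2|\geq2|z_1|$. From now on put
$$\e=\delta^{2h},\qquad\lambda=1-\e/\varpi,\qquad \Psi(\alpha,\beta,\gamma)=(\lambda^{1-\theta}\alpha,\lambda^\theta\beta,\gamma).$$
Since $\lambda\alpha=\alpha-\e/\beta$ and $\lambda\beta=\beta-\e/\alpha$, the map $\Psi$ is smooth on $\{r>C\delta\}\subset Y_0$. It is a diffeomorphism of this set onto the complement of a compact subset of $Y_\e$. Indeed, $\Psi$ preserves $\gamma$. If $|\gamma|/\delta^2$ is large, it acts on the level curve of $\gamma$ by the diffeomorphism $\beta\mapsto\lambda^\theta\beta$ of $\C^*$. In the remaining region $\theta$ is $0$ or $1$, and $\Psi$ is the identity in the coordinates $(\beta,\gamma)$ or $(\alpha,\gamma)$. We use $\Psi$ to identify the two sets. The complex structure $J_\e$ of $Y_\e$ then satisfies
\begin{equation}\label{Jest}
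|\na^l(J_\e-J)|\leq C_l\,\delta^{2h}r^{-2h-l}.
\end{equation}

\begin{lma}\label{model}
Let $P$ be a real quadratic form in $|z_1|^2,|z_2|^2$ such that the Hermitian form $Q=-(P_{1\bar1}+P_{2\bar2})$ is positive definite. For small $\delta$ there is a function $\varphi_\delta$ on $Y_\e$ such that $dd^c\varphi_\delta$ is a K\"ahler form with $\Ric>0$ on the compact region bounded by $\{r=2\sqrt\delta\}$, and
\begin{equation}\label{match}
|\na^l(\varphi_\delta-r^2-P)|\leq C_l\,r^{5-l}\qquad\text{for }\sqrt\delta\leq r\leq2\sqrt\delta.
\end{equation}
\end{lma}

\begin{proof}
We work on $Y_1$. By (\ref{Jest}), $Q$ is strictly plurisubharmonic near infinity. Let $\chi$ be convex and nondecreasing, constant below a large level, and equal to the identity above a larger one. Add to $\chi(Q)$ a small multiple of $|\alpha|^2+|\beta|^2+|\gamma|^2$, cut off in the region where $\chi(Q)=Q$. This gives a strictly plurisubharmonic function $\tilde Q$ on $Y_1$ which equals $Q$ near infinity.

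The same construction applied to $r^2$ gives an ALE metric with a global potential. The nowhere vanishing form $\beta^{-1}d\beta\wedge d\gamma$ defines a volume form on $Y_1$, and a multiple of it is Euclidean up to $\cO(r^{-2h})$. By (C) there is a Ricci flat metric
$$\omega_1=dd^cF_0,\qquad F_0=r^2+\cO(r^{-1}).$$
(These metrics are well known, see \cite{Suvaina}.) Since $\tr_{\omega_1}dd^cP=-Q+\cO(r^{-1})$, (C) also gives $F_1=P+\cO(r^{3/2})$ with $\tr_{\omega_1}dd^cF_1=-\tilde Q$.

On the region bounded by $\{r=2\delta^{-1/2}\}$ we have $|\delta^2dd^cF_1|\leq C\delta$, and
$$\log\frac{(\omega_1+\delta^2dd^cF_1)^2}{\omega_1^2}=-\delta^2\tilde Q+E,\qquad|\na^2E|\leq C\delta^3,$$
because $E$ is at least quadratic in $\delta^2dd^cF_1$ and $dd^cF_1=\cO(r^2)$. As $dd^c\tilde Q\geq c\,\omega_1$, the metric $dd^c(F_0+\delta^2F_1)$ has $\Ric>0$ on this region. The dilation $z\mapsto\delta z$ extends to a biholomorphism $Y_1\to Y_\e$. Let $\varphi_\delta$ correspond to $\delta^2F_0+\delta^4F_1$. It differs from $r^2+P$ by $O(\delta^3r^{-1}+\delta^{5/2}r^{3/2})$, with the corresponding bounds on derivatives. This gives (\ref{match}).
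\end{proof}

Let $T_j=\bigcup_{i>j}D_i$. We consider K\"ahler orbifolds $X_j$ with $\Ric>0$ whose underlying smooth space is obtained from $X$ by replacing small disjoint balls $B_i$ about $P_i$, $1\leq i<j$, by compact pieces of the corresponding surfaces $Y_\e$. We also require:

\smallskip
\noindent$(H_j)$ There is a biholomorphism from a neighborhood of $T_j$ in $X$ onto a neighborhood of $T_j$ in $X_j$, equal to the identity on $T_j$, which pulls the K\"ahler form back to $\omega_X+dd^c\chi$ for a smooth function $\chi$.

\smallskip
\noindent The orbifold $X_1=X$ has these properties.

\begin{prop}\label{step}
Given $X_j$ and a neighborhood $O_j$ of $D_{j+1}$, there is such an orbifold $X_{j+1}$ whose complex structure and metric agree with those of $X_j$ outside a compact subset of $O_j$. The ball $B_j$ can be taken arbitrarily small, and outside it the new metric is at least half the old one.
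\end{prop}

\begin{proof}
By $(H_j)$ we may work in a neighborhood of $T_j$ in $X$, with the form $\omega=\omega_X+dd^c\chi$. Its potential on $U_j$ is $\varphi=\varphi_j+\chi$. By (\ref{monomials}), a $\Gamma_j$-invariant monomial in $z,\bar z$ of degree less than $h$ is a monomial in $|z_1|^2,|z_2|^2$. After subtracting a constant and rescaling the coordinates, we have
\begin{equation}\label{taylor}
\varphi=r^2+P+O(r^6).
\end{equation}
The Ricci form at $P_j$ is $dd^cQ$, so $P$ satisfies the hypothesis of Lemma \ref{model}.

Extend $\theta$ from a small punctured ball about $P_j$ to a smooth function $X\setminus\{P_j\}\to[0,1]$. We require that it equal $1$ near $D_{j+1}\setminus\{P_j\}$, and that it vanish near $D_j\setminus\{P_j\}$ and outside a small compact neighborhood of $D_{j+1}$ in $O_j\cap(U_j\cup U_{j+1})$. Let $Z$ be the closure of $\{0<\theta<1\}$ in $X\setminus\{P_j\}$. By Lemma \ref{fan}(2), $1/\varpi$ is holomorphic near $Z$. Let $B_j=\{r<\sqrt\delta\}$. For small $\delta$ the maps
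$$\Psi_+(p)=\lambda(p)^{\theta(p)}\cdot p,\qquad\Psi_-(p)=\lambda(p)^{\theta(p)-1}\cdot p$$
are local diffeomorphisms near $Z\setminus B_j$. They differ by the holomorphic map $p\mapsto\lambda(p)\cdot p$, so $\Psi_+^*J=\Psi_-^*J$. This structure equals $J$ where $\theta$ is locally $0$ or $1$. Hence it extends by $J$ to a complex structure $J_\e$ outside $B_j$. Near $P_j$ it is the structure in (\ref{Jest}), since $\Psi$ is $\Psi_+$ in the coordinates $(\beta,\gamma)$ and $\Psi_-$ in the coordinates $(\alpha,\gamma)$. We can therefore replace $B_j$ by the corresponding piece of $Y_\e$. This defines the complex orbifold $X_{j+1}$.

Let $\eta$ be a cut off function equal to $1$ on $[0,4/3]$ and to $0$ on $[5/3,\infty)$. Define $\omega_\e$ to be $dd^c\varphi_\delta$ on the new piece, and
$$\omega_\e=dd^c_{J_\e}\big(\varphi+\eta(r/\sqrt\delta)(\varphi_\delta-\varphi)\big)$$
on the rest of the domain of $\varphi$. Away from $Z\cup\{r\leq2\sqrt\delta\}$ this is $\omega$, and we extend it by the old form. The only points of $Z$ outside $U_j$ lie on $D_{j+2}$. Near them $\varphi-\kappa\log|\varpi|^2$ is smooth for a suitable constant $\kappa$, and $\log|\varpi|^2$ is $J_\e$-pluriharmonic off $D_{j+2}$ because $\Psi_\pm$ preserve $\varpi$. So $\omega_\e$ is smooth there too, with a potential independent of $\e$.

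By (\ref{Jest}), (\ref{match}) and (\ref{taylor}), the $C^2$ norm of $(J_\e,\omega_\e)-(J,\omega)$ outside $B_j$ tends to $0$ with $\delta$. The change takes place in a fixed compact set, on which $\Ric(\omega)\geq c\,\omega$. Together with Lemma \ref{model}, this shows that for small $\delta$ the form $\omega_\e$ is K\"ahler, has $\Ric>0$, and satisfies the stated lower bound.

It remains to check $(H_{j+1})$. By Lemma \ref{fan}(2), $\lambda$ is holomorphic near $T_{j+1}\setminus\{P_{j+1}\}$ and equals $1$ on this set, while $\theta=1$ near $P_{j+1}$. So $\Psi_-$ is defined near $T_{j+1}$, is $(J_\e,J)$-holomorphic, and fixes $T_{j+1}$ pointwise. Its differential there is unipotent, because the $\C^*$ action preserves $T_{j+1}$. Hence it is a biholomorphism between neighborhoods of $T_{j+1}$. On the torus,
$$\omega_\e-\Psi_-^*\omega_X=dd^c_{J_\e}(\chi+\varphi_j-\varphi_j\circ\Psi_-).$$
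The function $\varphi_j-\varphi_j\circ\Psi_-$ differs from $\varphi_i-\varphi_i\circ\Psi_-$ by a multiple of $\log|\lambda^{\theta-1}|^2$, so it is smooth near $T_{j+1}$ in every chart $U_i$. Thus $\Psi_-^{-1}$ is the required map.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Choose relatively compact neighborhoods $O_j$ of $D_{j+1}$, $j\geq1$, which form a locally finite family, such that no three meet and $\int_{O_j}\Ric(\omega_X)^2\leq2^{-j}$. Since $X$ is complete and $P_j\to\infty$, there is a proper Lipschitz function on $X$ which is constant near each $P_j$. Apply Proposition \ref{step} for $j=1,2,\dots$, with $B_j$ so small that this function is constant on $B_j$. The process is locally finite and produces a smooth K\"ahler surface $M$ with $\Ric>0$.

On $X^\circ=X\setminus\bigcup B_j$ the new metric is at least a quarter of the original one. Our function extends by constants to a proper Lipschitz function on $M$, so $M$ is complete. The metric is unchanged outside $\bigcup O_j$, so $\int_M\Ric^2=\infty$.

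We have $D_j\cdot D_{j+1}>0$, and $D_j\cap D_i=\emptyset$ for $i\geq j+2$. So the classes of $D_1,D_2,\dots$ are independent in $H_2(X;\Q)$. Each $\partial B_j$ is a rational homology sphere. By the Mayer--Vietoris sequence, $H_2(X^\circ;\Q)$ is isomorphic to $H_2(X;\Q)$ and injects into $H_2(M;\Q)$. Hence $b_2(M)=\infty$.

Finally, $X^\circ$ is homotopy equivalent to the smooth locus of $X$. The latter contains $U_0=\C^2$ as the complement of a divisor, so it is simply connected. Each new piece is a Stein domain, so it is built from its boundary by handles of index at least two. Therefore $M$ is simply connected.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The manifold $M\times\mathbb{CP}^{n-2}$ has $\Ric>0$ and $b_2=\infty$. On $M\times\mathbb{CP}^{k-2}\times\C^{n-k}$ we have, for large $r$,
\[r^{2k-2n}\int_{B_r}\Ric^k\wedge\,\omega^{n-k}\geq c\int_{B^M_{r/2}}\Ric^2\to\infty.\qedhere\]
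\end{proof}

\section{Geometry of $X$}

The rest of the paper is devoted to the following statement.

\begin{prop}\label{toric}
$X$ carries a complete toric metric with $\Ric>0$ and $\int_X\Ric^2=\infty$.
\end{prop}

We first prescribe the Ricci form $dd^cu$ and then solve (\ref{MA}). Let $\Omega=\{t\geq s_+^{5/4}\}$.

\begin{lma}\label{ricci}
For each $N\geq5$ there is a smooth function $u$ on $\R^2$ such that:
\begin{enumerate}
\item $u-\la q_j,x\ra$ is smooth and strictly plurisubharmonic on $U_j$ for all $j$;
\item $u_s\geq-1$, $-1\leq u_t<0$ and $0<D^2u\leq2$;
\item $u\geq c|x|-C$ on any translate of a closed cone not containing $(0,1)$, and $\int\det D^2u=\infty$;
\item on $\Omega$ we have $|u_t|\leq Ce^{3u/(2N)}$, and $e^{-u}\geq cs^N$ when $s$ is large;
\item $e^{-u}\leq C\ell^N\exp(s/\ell+3t/\ell^{3/2})$ whenever $\ell\geq4$, $s\leq\ell$ and $t\geq0$, with $C$ independent of $\ell$.
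\end{enumerate}
\end{lma}

\begin{proof}
Call a function $F(x)$ admissible on an open set $O\subset X$ if, in each $U_i$, $F-\la q_i,x\ra$ is smooth and strictly plurisubharmonic on $O$ and tends to $-\infty$ at all points outside $O$. By (\ref{chart}),
\begin{equation}\label{linear}
\la v-q_i,x\ra=(1+\la v,\nu_i\ra)\log|z_1|^2+(1+\la v,\nu_{i+1}\ra)\log|z_2|^2.
\end{equation}
We start from
$$u_0=\log\int_0^{1/2}\mu^{N-1}e^{-\mu s-\mu^{3/2}t}\,d\mu.$$
Its Hessian is a covariance matrix of $v_\mu=-(\mu,\mu^{3/2})$, so $0<D^2u_0\leq1$. We claim that $\la v_\mu,\nu_j\ra\geq-1/2$. This is clear for $j=0$. For $j\geq1$ the product is $-\mu a_j(1-\sigma_j\sqrt\mu)$, and if $\mu a_j>1/2$ then $j\geq2$ and $\sigma_j\sqrt\mu>1$ by Lemma \ref{fan}(3). By (\ref{linear}), $u_0$ is admissible on the torus.

For $s>0$ and $t\geq0$ we have $e^{u_0}\leq Cs^{-N}$. Restricting the integral to $[1/\ell,2/\ell]$ gives (5) for $u_0$. For $t\geq0$ the function $V(\mu)=\mu s+\mu^{3/2}t$ is convex. Let $\mu_0$ be the largest $\mu\leq1/2$ with $V(\mu)\leq1$. Then $e^{u_0}\geq c\mu_0^N$, and $V(\mu)\geq\mu/\mu_0$ for $\mu_0<\mu\leq1/2$. Splitting the integral at $\mu_0$, we get
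$$|\partial_tu_0|\leq\mu_0^{3/2}+Ce^{-u_0}\mu_0^{N+3/2}\leq C\mu_0^{3/2}\leq Ce^{3u_0/(2N)}.$$
So $u_0$ satisfies (4) and (5).

Next, in the coordinates of $U_j$, let
$$F_j=\la q_j,x\ra+\delta_j\log(1+|z_1|^2+|z_2|^2).$$
Up to a bounded error, $F_j$ is the maximum of three linear functions $\la v,x\ra$, and $\na F_j$ lies in the convex hull of the three vectors $v$. For small $\delta_j>0$ these are $q_j$ and two nearby points on the segments from $q_j$ to $q_{j\pm1}$, where we set $q_{-1}=q_0+(1,0)$. They have negative second component and satisfy $\la v,\nu_i\ra\geq-1$, strictly for $i\neq j,j+1$. By (\ref{linear}), $F_j$ is admissible on $U_j$. We may assume $D^2F_j\leq1$. For each integer $K\geq1$, the function $F_0+Ks$ is admissible on $U_0\setminus D_1$. Arrange all the functions $F_j$ and $F_0+Ks$ in one sequence $G_1,G_2,\dots$.

Let $\Omega'=\Omega\cap\{u_0\leq0\}$. On $\Omega'$, (5) gives $s_-\leq C_\ell+3\ell^{-1/2}t$ for each $\ell\geq4$. So $|s|=o(t)$ at infinity in $\Omega'$, and (5) with $\ell=t$ gives $u_0\geq-C-N\log t$ for large $t$. It follows that each $G_i-u_0$ is bounded above on $\Omega'$.

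Fix a smooth convex function $\vartheta$ with $\vartheta(y)=|y|/2$ for $|y|\geq1$, and consider the regularized maximum
$${\max}_L(F,G)=\tfrac12(F+G)+L\vartheta\big((F-G)/L\big).$$
It is at least $\max(F,G)$, with equality where $|F-G|\geq L$. Its gradient is a convex combination of $\na F$ and $\na G$. Its Hessian is the same combination of the Hessians, plus $L^{-1}\vartheta''\,d(F-G)^{\otimes2}$. If $F$ and $G$ are admissible on $O$ and $O'$, then ${\max}_L(F,G)$ is admissible on $O\cup O'$. Define
$$u_i={\max}_{L_i}(u_{i-1},G_i-C_i).$$
The sets on which the $u_i$ are admissible increase to $X$. Fix increasing compact subsets $K_i$ of these sets whose interiors cover $X$. The gradients at each stage are bounded, so we can choose $L_i$ such that the extra term in the Hessian is at most $2^{-i}$. Then choose $C_i$ so large that $u_i=u_{i-1}$ on $K_{i-1}\cup\Omega'$.

The limit $u$ satisfies (1) and (2). Also $u\geq u_0$, with equality on $\Omega'$. So $\na u=\na u_0$ on $\Omega'$, while $u>0$ and $|u_t|\leq1$ on $\Omega\setminus\Omega'$. This gives (4) and (5). Finally, $u\geq\la v,x\ra-C_v$ for $v=q_j$ and for $v=q_0+(K,0)$. Every unit vector other than $(0,1)$ has positive product with one of these $v$. The image of $\na u$ contains the interior of their convex hull, which has infinite area. This proves (3).
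\end{proof}

We now build a barrier. Choose a smooth function $H$ on $\R$ with
$$H(r)=C_0-r-e^{r/4}\ \ (r\leq1),\qquad H(r)=C_0+r^{5/4}\ \ (r\geq2),$$
and let $\cD=\frac54-r\frac{d}{dr}$. After adding a large constant to $H$, we have
$$H\geq r_+^{5/4},\qquad c(1+r_-)\leq\cD H\leq C(1+r_-),\qquad|\cD^2H|\leq C\,\cD H.$$
Fix $N\geq5$ so large that $\kappa=2/(N+2)$ satisfies $\kappa|\cD^2H|\leq\frac12\cD H$. Let $u$ be given by Lemma \ref{ricci} and put $\rho=e^{-u}$. For $y\geq0$ and constants $A,y_*>0$, set $\hat y=y+y_*$, $\ell=\ell(y)=(A\hat y)^\kappa$, and
$$\bar\tau(s,y)=\ell^{5/4}H(s/\ell),\qquad\bar m(s,y)=\int_{-\infty}^{\bar\tau(s,y)}\rho(s,t)\,dt.$$
Note that $(s,\bar\tau)\in\Omega$. By Lemma \ref{ricci}(3), $\bar m(\cdot,y)$ is integrable near $s=-\infty$.

\begin{lma}\label{barrier}
If $A$ and then $y_*$ are chosen large enough, then $\bar\tau_{ss}+\bar m_{yy}\leq0$ on $\R\times[0,\infty)$.
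\end{lma}

\begin{proof}
Let $r=s/\ell$. The constants below do not depend on $A$ or $y_*$, and $\ell$ is as large as we wish once $y_*$ is large. We have $\bar\tau_{ss}=\ell^{-3/4}H''$, $\hat y^{-2}=A^2\ell^{-N-2}$, and
$$\hat y\bar\tau_y=\kappa\ell^{5/4}\cD H>0,\qquad\hat y^2\bar\tau_{yy}=\ell^{5/4}(\kappa^2\cD^2H-\kappa\cD H)\leq-\tfrac12\hat y\bar\tau_y.$$
Therefore
$$\bar m_{yy}=\rho\,(\bar\tau_{yy}+|u_t|\bar\tau_y^2)\leq\rho\,\bar\tau_y\Big(|u_t|\bar\tau_y-\frac1{2\hat y}\Big).$$

Suppose $r\geq1$. By Lemma \ref{ricci}(4), $\rho\geq c\ell^N$ and $|u_t|\leq C\ell^{-3/2}$. So $|u_t|\bar\tau_y\leq C\ell^{-1/4}/\hat y\leq1/(4\hat y)$, and
$$\bar\tau_{ss}+\bar m_{yy}\leq(C-cA^2)\ell^{-3/4}.$$
We fix $A$ so that this is negative.

Suppose $r\leq1$. By Lemma \ref{ricci}(5),
$$\rho\leq C\ell^N\exp\big(r+3\ell^{-1/4}H(r)\big)\leq C\ell^Ne^{3r/4}.$$
Since $N\geq5$, we get $\rho|u_t|\leq C\rho^{1-3/(2N)}\leq C\ell^{N-3/2}e^{r/2}$. Hence
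$$\bar\tau_{ss}+\bar m_{yy}\leq-\tfrac1{16}\ell^{-3/4}e^{r/4}+CA^2\ell^{-1}(1+r_-)^2e^{r/2},$$
which is negative when $\ell$ is large.
\end{proof}

We can now choose the moment polygon, that is, the K\"ahler class. Take $0=y_0<y_1<\cdots\to\infty$ with $\ell(y_{j-1})^{1/4}\geq\sigma_j$. Let $G$ be the convex function on $[0,\infty)$ with $G(0)=0$ and slope $\sigma_j$ on $[y_{j-1},y_j]$. Its right derivative satisfies
\begin{equation}\label{slope}
G'(y)\leq\ell(y)^{1/4}=\lim_{s\to-\infty}\bar\tau(s,y)/|s|.
\end{equation}
The polygon $\Delta=\{(p,y):y\geq0,\ p\geq G(y)\}$ lies in the first quadrant. It has inner normals $\nu_j$ and vertices $v_j=(G(y_j),y_j)$.

From here on $n$ is a large integer indexing an approximation. Choose $L\geq n+2\ell(n)$ so large that the integral of $\rho$ over $\{s\leq L,\ t\leq\bar\tau(s,n)\}$ exceeds the area of $\Delta\cap\{y\leq n,\ p\leq G(n)+n\}$. For $0\leq y\leq n$, let $\bar\tau_n$ be the $C^1$ function which equals $\bar\tau$ for $s\leq L$ and is affine in $s$ for $s\geq L$. Let $0<\zeta(s)\leq1$ be smooth and equal to $1$ for $s\leq L$. Choose a smooth function $0<\rho_n\leq\rho$ which equals $\zeta\rho$ on $\{t\leq\bar\tau_n(s,n)\}$ and has integral at most $1$ over the complement of this set. Put $\bar m_n=\int_{-\infty}^{\bar\tau_n}\rho_n\,dt$. If $\zeta$ drops quickly enough after $L$, then $\rho_n$ is integrable and, by Lemma \ref{barrier},
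\begin{equation}\label{super}
(\bar\tau_n)_{ss}+(\bar m_n)_{yy}\leq e(s),\qquad\text{where }e\geq0\text{ and }\int e\,ds\leq n^{-2}.
\end{equation}
Choose $p_n\geq G(n)+n$ such that $\Delta_n=\Delta\cap\{y\leq n,\ p\leq p_n\}$ has area $\int\rho_n$. By (A), there is a smooth convex function $\phi_n$ with $\phi_n(0)=0$ and $\det D^2\phi_n=\rho_n$, whose gradient is a diffeomorphism of $\R^2$ onto the interior of $\Delta_n$. On each compact set, $\rho_n=\rho$ for large $n$.

The recession function of $\phi_n$ is the support function of $\Delta_n$. So $\partial_t\phi_n(s,\cdot)$ maps $\R$ onto $(0,n)$, and we can define functions $\tau$, $p$, $m$ on $\R\times(0,n)$ by
$$\na\phi_n(s,\tau(s,y))=(p(s,y),y),\qquad m(s,y)=\int_{-\infty}^{\tau(s,y)}\rho_n(s,t)\,dt.$$
The next lemma is the main estimate.

\begin{lma}\label{key}
For $0<y<n$, we have $I(y):=\int_\R(m-\bar m_n)_+\,ds\leq2$.
\end{lma}

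\begin{proof}
Implicit differentiation gives $p_y=-\tau_s$ and $p_s=\rho_n\tau_y=m_y$. So the equation takes the divergence form $\tau_{ss}+m_{yy}=0$. The functions $v=\tau-\bar\tau_n$ and $w=m-\bar m_n$ have the same sign at each point. By (\ref{super}) and Kato's inequality, applied in $s$ and in $y$ separately,
\begin{equation}\label{kato}
0\leq(v_+)_{ss}+(w_+)_{yy}+e
\end{equation}
in the sense of distributions.

We claim that $v_+$ grows sublinearly in $s$. Let $(p',y')=\na\phi_n(s',t')$ be an interior point of $\Delta_n$ with $y'>y$. Since $\na\phi_n$ is monotone,
$$(\tau-t')(y'-y)\leq(s-s')(p-p').$$
As $G(y)\leq p\leq p_n$, we get $v_+\leq C(1+|s|)$ locally uniformly in $y$, and
$$\limsup_{s\to-\infty}\frac{\tau}{|s|}\leq\frac{p'-G(y)}{y'-y},\qquad\limsup_{s\to\infty}\frac{\tau}{s}\leq\frac{p_n-p'}{y'-y}.$$
In the first inequality let $p'\to G(y')$ and then $y'\to y$. In the second let $p'\to p_n$. By (\ref{slope}) and $\bar\tau_n\geq0$, we obtain $v_+=o(|s|)$ for each $y$.

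Let $0\leq\eta\in C_c^\infty(0,n)$. Let $0\leq\chi_R(s)\leq1$ be a cut off function equal to $1$ on $[-R,R]$, supported in $[-2R,2R]$, with $|\chi_R''|\leq CR^{-2}$. Testing (\ref{kato}) against $\eta\chi_R$ gives
$$0\leq\frac{C}{R^2}\iint_{|s|\leq2R}v_+\eta+\iint w_+\eta''\chi_R+n^{-2}\int\eta.$$
By the claim and dominated convergence, the first term tends to $0$ as $R\to\infty$. Also $w_+$ is bounded by the integrable function $\int_\R\rho_n(s,t)\,dt$. Hence $I$ is continuous and $I(y)+y^2/(2n^2)$ is convex. As $y\to0$ we have $I\to0$. As $y\to n$, $I$ tends to the integral of $\rho_n$ over $\{t>\bar\tau_n(s,n)\}$, which is at most $1$. The lemma follows.
\end{proof}

\begin{lma}\label{limit}
Equation (\ref{MA}) has a smooth convex solution $\phi$ on $\R^2$ whose Legendre transform $\psi$ is bounded on bounded subsets of $\Delta$ and is $+\infty$ outside $\Delta$.
\end{lma}

\begin{proof}
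We first bound $\partial_t\phi_n$. Suppose $\na\phi_n(x)=(p,y)$ with $y>y_1$. Since $\sigma_2>3$, the points $(p-\alpha,y-\beta)$ with $0<\beta<y-y_1$ and $2\beta<\alpha<3\beta$ lie in $\Delta_n$. They fill a triangle of area $(y-y_1)^2/2$. By monotonicity, their preimages $x'$ satisfy $\la(2,1),x'-x\ra\leq0$ or $\la(3,1),x'-x\ra\leq0$. By Lemma \ref{ricci}(3), the integral of $\rho$ over these two half planes is locally bounded in $x$. So $\partial_t\phi_n$ is locally bounded, uniformly in $n$.

Next we bound the whole gradient. Given $R$, let $Y$ be any common upper bound for the $\partial_t\phi_n$ on $[-R-2,R+2]^2$. For large $n$, Lemma \ref{key} gives
$$\int_{-\infty}^{R+2}m(s,Y+2)\,ds\leq2+\int_{-\infty}^{R+2}\bar m(s,Y+2)\,ds=C,$$
with $C$ independent of $n$. Pick $s'\in[R+1,R+2]$ with $m(s',Y+2)\leq C$. Since $\rho$ increases with $t$, this implies $\tau(s',Y+2)\leq C$ for large $n$. Moreover
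$$\int_0^{Y+2}\big(p(s',y)-G(y)\big)\,dy=\int_{-\infty}^{s'}m(s,Y+2)\,ds\leq C,$$
because both sides are the area of the image of $\{s<s',\ \partial_t\phi_n<Y+2\}$. So $p(s',y')\leq C$ for some $y'\in[Y+1,Y+2]$. The point $x'=(s',\tau(s',y'))$ has both coordinates in $[R+1,C]$, and $|\na\phi_n(x')|\leq C$. For $x\in[-R,R]^2$,
$$\la\na\phi_n(x),x'-x\ra\leq\la\na\phi_n(x'),x'-x\ra\leq C.$$
Both components of $\na\phi_n$ are positive, so $|\na\phi_n(x)|\leq C$.

A subsequence of $\phi_n$ therefore converges locally uniformly to an Alexandrov solution $\phi$ of (\ref{MA}). It is smooth by (A), and $\na\phi\in\Delta$, so $\psi=+\infty$ outside $\Delta$. Since $Y$ can be taken arbitrarily large, the points $x'$ show that $\phi_t$ is unbounded.

Given a large number $a$, we can thus find $T>0$ with $\phi(0,T)>aT$. There is then an open cone $\mathcal C$ about $(0,1)$ such that $\phi_n>aT$ on $\mathcal C\cap\{|x|=T\}$ for large $n$. By convexity, $|\na\phi_n|>a$ on $\mathcal C_T=\mathcal C\cap\{|x|\geq T\}$. Let $\psi_n\geq0$ be the Legendre transform of $\phi_n$, and let $\Delta^a$ be the set of points of $\Delta$ of norm at most $a$. By Lemma \ref{ricci}(3),
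$$\int_{\Delta^a}|\na\psi_n|^3\leq\int_{\R^2\setminus\mathcal C_T}|x|^3\rho<\infty.$$
Also $\psi_n$ vanishes at $\na\phi_n(0)\in\Delta^a$. As in \cite{BB}, Morrey's inequality now bounds $\psi_n$ uniformly on $\Delta^a$. Since $0\leq\psi\leq\liminf\psi_n$, we are done.
\end{proof}

\section{Proof of Proposition \ref{toric}}

Let $\phi$ be given by Lemma \ref{limit}, so that $\na\phi$ is a diffeomorphism onto the interior of $\Delta$. Put $\xi=(1,1)$ and $f=\partial_\xi\phi>0$.

\begin{lma}\label{proper}
A subset of the torus is relatively compact in $X$ if and only if $f$ is bounded on it. If $\la v_k,\xi\ra>b$, then $\{f\leq b\}$ is relatively compact in $U_0\cup\dots\cup U_{k-1}$.
\end{lma}

\begin{proof}
In $U_j$, the function $\phi-\la v_j,x\ra$ is convex and nondecreasing in $\log|z_1|^2$ and $\log|z_2|^2$, and it is at least $-\psi(v_j)$. So its derivatives in these variables are bounded on $\{|z|\leq C\}$, and hence so is $f$.

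Conversely, suppose $f(x_i)\leq b$. We may assume that $\na\phi(x_i)$ converges. There is $j<k$ such that the limit lies on no edge of $\Delta$ other than the two through $v_j$. Let $e_1,e_2$ be the basis dual to $\nu_j,\nu_{j+1}$. For a small $c>0$ and large $i$ we have $\na\phi(x_i)+ce_l\in\Delta$, so
$$c\log|z_l|^2=\la x_i,ce_l\ra\leq\psi(\na\phi(x_i)+ce_l)-\psi(\na\phi(x_i))\leq C.$$
Thus the sequence stays in a compact subset of $U_j$.
\end{proof}

The next estimate is of Cheng--Yau type \cite{CY}. It resembles the bound $|\na f|\leq C$ for the potential of a steady soliton.

\begin{lma}\label{gradient}
Let $\omega=dd^c\tilde\phi(x)$ be a smooth K\"ahler form on an invariant open subset of $X$, with $\det D^2\tilde\phi=e^{-u}$. Suppose that $\tilde f=\partial_\xi\tilde\phi$ is smooth and nonnegative, and that $\{\tilde f\leq a\}$ is compact. Then $|\partial\tilde f|^2\leq Ca$ on $\{\tilde f\leq a/2\}$, with an absolute constant $C$.
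\end{lma}

\begin{proof}
Let $\Box=\tr_\omega dd^c$ and $W=|\partial\tilde f|^2=\partial_\xi^2\tilde\phi$. Let $B$ be the Hermitian endomorphism defined by $dd^c\tilde f$. Differentiating the equation and using Lemma \ref{ricci}(2), we get
$$\tr B=\Box\tilde f=-\partial_\xi u\leq2,\qquad\Box W=|B|^2-\partial_\xi^2u\geq|B|^2-4.$$
Also $\partial W=B\,\partial\tilde f$. These relations extend across the divisors by continuity. Let $d=a-\tilde f$. At a positive maximum of $Wd^2$ on $\{\tilde f\leq a\}$, $\partial\tilde f$ is an eigenvector of $B$ with eigenvalue $\mu=2W/d$. The other eigenvalue is $\Box\tilde f-\mu$. At this point
\begin{align*}
0\geq W\,\Box\log(Wd^2)&\geq(\Box\tilde f-\mu)^2-4-\mu\Box\tilde f-\tfrac12\mu^2\\
&\geq\tfrac12\mu^2-6\mu-4.
\end{align*}
So $\mu\leq C$, and the maximum of $Wd^2$ is $\mu d^3/2\leq Ca^3$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{toric}]
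We first show that $dd^c\phi$ is a toric metric on $X$. Let $O$ be a relatively compact invariant open set. By Lemma \ref{proper}, there is $a$ such that $f(x+\xi)+1\leq a/4$ on $O$. There is also a compact invariant set $K$ whose interior contains the closure of $\{x:f(x-\xi)\leq a+1\}$. Choose $b>a+1+\sup_Kf$ such that $\la v_{k-1},\xi\ra<b<\la v_k,\xi\ra$ for some $k$, and put
$$\Delta'=\Delta\cap\{p+y\leq b\},\qquad E=\{f<b\}.$$
Let $X'$ be the compact toric orbifold of $\Delta'$, and let $\hat\omega=dd^c\hat\phi$ be an invariant K\"ahler metric on it with moment polygon $\Delta'$ (see \cite{Abreu}). By Lemma \ref{proper}, $E$ is relatively compact in $U_0\cup\dots\cup U_{k-1}$, which is an open subset of both $X$ and $X'$.

By Lemma \ref{ricci}(1), the density $\rho$ defines a smooth positive volume form on $X$, and $\int_E\rho$ is the area of $\Delta'$. Choose uniformly bounded, smooth, positive, invariant volume forms on $X'$ with the same mass, whose densities $\rho_i'$ equal $\rho$ on $K$ and converge to $\rho1_E$ in $L^1$. By (B) they are the volume forms of invariant metrics $\omega_i=dd^c\phi_i'$, where $\phi_i'-\hat\phi$ is smooth on $X'$. The Legendre transforms satisfy
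$$\int_{\Delta'}|\na\psi_i'|^3=\int|x|^3\rho_i'\leq C.$$
By Morrey's inequality and the uniqueness in (A), $\psi_i'\to\psi$ uniformly on the interior of $\Delta'$, after adding constants. Hence $\phi_i'$ converges uniformly to the Legendre transform $\phi'$ of $\psi|_{\Delta'}$, and $|\phi_i'-\hat\phi|\leq C$. Note that $\phi'=\phi$ on $E$ and $\partial_\xi\phi'=\min(f,b)$.

The moment map $f_i=\partial_\xi\phi_i'$ is smooth on $X'$. By convexity, for large $i$,
$$\partial_\xi\phi'(x-\xi)-1\leq f_i(x)\leq\partial_\xi\phi'(x+\xi)+1.$$
So $f_i\leq a/4$ on $O$, and $\{f_i\leq a\}$ lies in the interior of $K$. Let $d=a/2-f_i$ and $\Box=\tr_{\omega_i}dd^c$. Lemma \ref{gradient} and $\Box f_i\leq2$ give $\Box\log d\geq-C/d^2$ on $\{d>0\}$.

On $K$, the volume form and the Ricci form of $\omega_i$ do not depend on $i$. Hence $\Lambda=\tr_{\hat\omega}\omega_i$ is bounded below there and comparable to $\tr_{\omega_i}\hat\omega$. The Aubin--Yau inequality \cite{Yau-1978} gives $\Box\log\Lambda\geq-C_1\tr_{\omega_i}\hat\omega$. At a maximum of
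$$\log\Lambda-(C_1+1)(\phi_i'-\hat\phi)+2\log d$$
on $\{d>0\}$, we get $\tr_{\omega_i}\hat\omega\leq C/d^2$. Therefore $\Lambda d^2\leq C$, and the $\omega_i$ are uniformly equivalent to $\hat\omega$ on $O$. The interior Evans--Krylov estimate for the complex Monge--Amp\`ere equation \cite{Wang} and Schauder theory bound all derivatives of $\phi_i'-\hat\phi$ locally in $O$. So $\phi-\la v_j,x\ra$ is smooth and strictly plurisubharmonic on $O\cap U_j$. As $O$ is arbitrary, $\omega_X=dd^c\phi$ is a toric metric.

By Lemma \ref{proper}, $f$ is proper on $X$. Lemma \ref{gradient} now gives $|\partial f|^2\leq C(1+f)$. Thus $\sqrt{1+f}$ is proper and Lipschitz, and $\omega_X$ is complete. Its Ricci form $dd^cu$ is positive by Lemma \ref{ricci}(1). Finally, $\int_X\Ric^2$ is a positive multiple of $\int\det D^2u$, which is infinite by Lemma \ref{ricci}(3).
\end{proof}

\end{document}
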